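\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{{\mathbb{S}^{n+1}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
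\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[A uniform eigenvalue estimate for minimal hypersurfaces]{A uniform eigenvalue estimate for embedded minimal hypersurfaces in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\geq2$ there is a constant $c_n>0$ such that the first non-zero Laplace eigenvalue of every closed embedded minimal hypersurface in $\mathbb{S}^{n+1}$ is at least $\frac n2+c_n$. The constant depends on the dimension alone. In previous improvements of the Choi--Wang bound $\frac n2$, the gain depends on the curvature or on other data of the hypersurface, and has no positive lower bound.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma^n$, $n\geq2$, be a smooth closed minimal hypersurface embedded in the round unit sphere $\Sp$, and let $\lambda_1(\Sigma)$ be the first non-zero eigenvalue of $-\Delta^\Sigma$. The coordinate functions show that $\lambda_1(\Sigma)\leq n$, and Yau \cite{Yau82} conjectured that equality always holds. Choi \& Wang \cite{CW83} proved that
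\begin{equation}\label{CW}
\lambda_1(\Sigma)\geq\frac n2,
\end{equation}
and this inequality is known to be strict \cite{BB04,Bre13}. Duncan, Sire \& Spruck \cite{DSS24} quantified the strictness in all dimensions: if $\Lambda=\max_\Sigma\|A\|$, where $A$ is the second fundamental form, then
\begin{equation}\label{DSS}
\lambda_1(\Sigma)\geq\frac n2+\frac{a_n}{\Lambda^6+b_n}
\end{equation}
with explicit $a_n,b_n>0$. The purpose of this paper is to remove the dependence on $\Lambda$.

\begin{thm}\label{A}
For each $n\geq2$ there is a constant $c_n>0$, depending only on $n$, such that every closed embedded minimal hypersurface $\Sigma^n\subset\Sp$ satisfies
\[
\lambda_1(\Sigma)\geq\frac n2+c_n .
\]
\end{thm}

\begin{rmk}
Theorem \ref{A} falls short of Yau's conjecture, which corresponds to $c_n=\frac n2$. The proof uses no compactness theory for minimal hypersurfaces, and a value of $c_n$ could be extracted from it. That value would be very small, and we do not compute it. For moderate $\Lambda$, the explicit bounds recalled below should be numerically better.
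\end{rmk}

A closed orientable surface of genus $\mathsf g$ satisfies $\lambda_1\cdot\operatorname{Area}\leq8\pi\lfloor\frac{\mathsf g+3}{2}\rfloor$ by the Yang--Yau inequality \cite{YY80,EI84}. Theorem \ref{A} therefore lowers the area bound that follows from \eqref{CW} by a factor independent of the genus:

\begin{cor}
A closed embedded minimal surface $\Sigma^2\subset\mathbb S^3$ of genus $\mathsf g$ satisfies
\[
\operatorname{Area}(\Sigma)\leq\frac{8\pi}{1+c_2}\bigg\lfloor\frac{\mathsf g+3}{2}\bigg\rfloor .
\]
\end{cor}

Let us compare Theorem \ref{A} with earlier work. An estimate of the type \eqref{DSS} was first found by Zhao \cite{Zha23} for $n=2$. The gain over $\frac n2$ was raised to the order $\Lambda^{-2}$ by Jim\'enez, Tapia Chinchay \& Zhou \cite{JTZ26} and by Yu \cite{Yu26}. The strongest general result that we know of is due to Zhao \cite{Zha26}, whose gain is comparable, in each dimension, to
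\[
\frac{1+\min_\Sigma\|A\|}{\Lambda}.
\]
As pointed out in \cite{Zha26}, a gain depending only on $n$ has been missing. Indeed, for embedded minimal surfaces in $\mathbb S^3$ with genus tending to infinity one has $\min_\Sigma\|A\|=0$ and $\Lambda\to\infty$, so all of these gains tend to zero. The gain supplied by the compactness theorem of Choi \& Schoen \cite{CS85} depends on the genus.

Under additional hypotheses the full equality $\lambda_1=n$ is known. See Choe \& Soret \cite{CS09} for certain symmetric surfaces, Tang \& Yan \cite{TY13} for isoparametric hypersurfaces, and the recent preprint of Chen \cite{Che26} for hypersurfaces of constant scalar curvature. A proof of the general conjecture was proposed by Zeng \cite{Zen25}. The later papers \cite{Zha26,Yu26} treat the conjecture as open, and we make no use of \cite{Zen25}.

The proof of Theorem \ref{A} runs as follows. If $\lambda_1$ is close to $\frac n2$, Reilly's formula produces an approximate first eigenfunction $u$ which is also localised in the spectrum of the Dirichlet-to-Neumann operator. The tensor $u\,\nu\otimes\nu$ on the cone over $\Sigma$, where $\nu$ is the unit normal, is then almost a Hessian. This has two consequences: nearby sheets of the cone are almost parallel, however many sheets there are, and local averages of $\nabla u$ are small. Together these force $\nabla u$ itself to be small on a substantial set, which contradicts the eigenvalue equation.

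Section \ref{s2} contains the estimate for the angle between nearby sheets, which is a statement about weighted minimal hypersurfaces in Euclidean space. Theorem \ref{A} is proved in Section \ref{s3}. Throughout, $D$ and $\Delta$ are ambient operators, $\nabla$ is the gradient along a hypersurface, and $c,C$ are positive constants that depend only on the dimension unless stated otherwise.

\section{A tilt estimate for weighted minimal hypersurfaces}\label{s2}

Let $M\subset\R^d$, $d\geq3$, be a smooth embedded minimal hypersurface, not necessarily complete. Let $\nu$ be its unit normal, $P=I-\nu\otimes\nu$ the tangential projection and $\cH$ the area measure. Let $\Psi\geq0$ be a non-zero Lipschitz function with compact support in $M$. We put $m=\Psi\cH$, $|m|=m(M)$ and $g=\nabla\log\Psi$. By minimality,
\begin{equation}\label{fv}
\int\Div_MX\,dm=-\int X\cdot g\,dm\qquad\text{for Lipschitz }X:M\to\R^d .
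\end{equation}
For a matrix-valued distribution $F$ we write $(\curl F)_{lij}=\partial_lF_{ij}-\partial_iF_{lj}$. We assume in this section that, as distributions on $\R^d$,
\begin{equation}\label{hyp}
\curl(\nu\otimes\nu\,m)=\Div\cW+\mathbf c\,m,\qquad|\mathbf c|+|g|\leq\gamma\quad m\text{-a.e.},
\end{equation}
for tensor fields $\cW\in L^2(\R^d)$ and $\mathbf c$, and a function $\gamma\in L^2(m)$. We set
\[
\cE=\int\gamma^2\,dm+\int_{\R^d}|\cW|^2\,dx,\qquad
\gamma^*(y)=\sup_{r>0}\frac1{m(B_r(y))}\int_{B_r(y)}\gamma\,dm\quad(y\in\supp m).
\]
The centred maximal operator of any Radon measure on $\R^d$ is bounded on $L^2$ with a dimensional constant \cite[Theorem 2.19]{Mat95}. Thus $\int(\gamma^*)^2dm\leq C\cE$. Moreover $k*(\gamma m)\leq\gamma^*\,(k*m)$ on $\supp m$ for every radially non-increasing kernel $k\geq0$.

Fix $p=4d^2$, write $\langle z\rangle=(1+|z|^2)^{1/2}$, and for $s>0$ define
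\[
K_s(z)=s^{-d}\langle z/s\rangle^{-p-2},\qquad J_s(z)=p^{-1}s^{2-d}\langle z/s\rangle^{-p},\qquad L_s(z)=s^{-d}\langle z/s\rangle^{2-p}.
\]
These kernels satisfy
\begin{equation}\label{ker}
DJ_s=-zK_s,\qquad s\partial_sK_s=\Delta J_s,\qquad pJ_s=(s^2+|z|^2)K_s=s^2\sqrt{K_sL_s}.
\end{equation}
The mass and the tilt at scale $s$ are measured by
\[
\kappa_s=J_s*m,\qquad I_s(y)=\int K_s(y-y')\,|\nu(y)\wedge\nu(y')|^2\,dm(y').
\]
Put $\beta(t)=\min(t,1/t)^{1/4}$. Directly from the definitions,
\begin{gather}
s|D\kappa_s|\leq p\kappa_s,\qquad|s\partial_s\kappa_s|\leq p\kappa_s,\qquad m(B_s(x))\leq Cs^{d-2}\kappa_s(x),\label{basic}\\
\kappa_s(x)\leq C\langle(x-y)/s\rangle^{p}\kappa_s(y),\qquad\beta(\kappa_s(x))\leq C\langle(x-y)/s\rangle^{p/4}\beta(\kappa_s(y)).\label{har}
\end{gather}
Sums over $s$ always run over the dyadic numbers $s\in2^{\mathbb Z}$.

\begin{lem}\label{growth}
If $y\in\supp m$ and $s\gamma^*(y)\leq\frac14$, then $s\partial_s\kappa_s(y)\geq\frac12\kappa_s(y)$. Consequently
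\begin{equation}\label{cross}
\int_{\{s\gamma^*(y)\leq1/4\}}\beta(\kappa_s(y))\frac{ds}s\leq C,\qquad\sum_{s\leq1}\beta(\kappa_s(y))\leq C\big(1+\gamma^*(y)^2\big).
\end{equation}
\end{lem}

\begin{proof}
Let $z$ be the position relative to $y$, and let $t=|z|^2/(s^2+|z|^2)$. Then $s\partial_s\kappa_s=p\int tJ_s\,dm-(d-2)\kappa_s$. Apply \eqref{fv} to $X=\langle z/s\rangle^{-1}J_s(z)z$. Since $1-t\leq\langle z/s\rangle^{-1}\leq1$ and $|X|\leq sJ_s$, we get
\[
(d-1-s\gamma^*)\kappa_s\leq(p+d)\int tJ_s\,dm .
\]
As $\frac p{p+d}\geq1-\frac1{4d}$, this gives $s\partial_s\kappa_s\geq(\frac34-s\gamma^*)\kappa_s$. The first bound in \eqref{cross} follows. So does the second, because at most $1+\log_2^+(4\gamma^*)$ dyadic $s\leq1$ have $s\gamma^*>\frac14$.
\end{proof}

The next proposition is the main geometric ingredient of the paper. It requires no bound on the density or the curvature of $M$.

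\begin{prop}\label{tilt}
For every $N\geq1$,
\[
\sum_s\int_{\{1/N\leq\kappa_s\leq N\}}I_s\,dm\leq C(d,N)\,\cE .
\]
\end{prop}

\begin{proof}
We mollify $\nu\otimes\nu\,m$ and follow its second elementary symmetric function as the scale grows, up to the level $\kappa_s=1$. The underlying idea, that a mollified convex function is jointly convex in the position and the scale, is familiar from Kiselman's minimum principle \cite{Kis78}.

\emph{Step 1: identities.} We drop the index $s$, and evaluate kernels at $z=x-y$, where $y$ is the variable of integration. Define functions of $x\in\R^d$ by
\begin{gather*}
B=K*(\nu\otimes\nu\,m),\quad\theta=\tr B,\quad T=\theta I-B=K*(Pm),\quad\Xi=J*(\nu\otimes\nu\,m),\\
q=\tfrac12(\theta^2-|B|^2)=\tfrac12\iint K(x-y)K(x-y')|\nu(y)\wedge\nu(y')|^2\,dm\,dm,\\
w=\Div\Xi=-\int K\,(z\cdot\nu)\nu\,dm,\qquad w'=\Div B=-(p+2)\int K\,\frac{(z\cdot\nu)\nu}{s^2+|z|^2}\,dm,\\
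Y=J*(gm),\qquad Y'=K*(gm),\qquad\Gamma=\curl\Xi,\qquad\Gamma'=\curl B .
\end{gather*}
Applying \eqref{fv} to $J$ or $K$ times a constant vector, and to $Jz$, gives
\begin{gather}
D\kappa=w+Y,\quad D\theta=w'+Y',\quad\Div T=Y',\quad\Gamma_{lii}=Y_l,\quad\Gamma'_{lii}=Y'_l,\label{id1}\\
s\partial_s\kappa=\kappa+\int K(z\cdot\nu)^2\,dm-\int J\,z\cdot g\,dm.\label{id2}
\end{gather}
Here and below, repeated indices are summed. From \eqref{ker} we also have the crude bound
\begin{equation}\label{crude}
s^2\theta+s^2\sqrt q+s|w|+s^3|w'|+s|\Gamma|+s^3|\Gamma'|\leq C\kappa .
\end{equation}

Suppose that $\xi=\int K\phi\,\nu\,dm$ for a scalar $\phi$. By Cauchy--Schwarz, $T(\xi,\xi)^2\leq B(T\xi,T\xi)\int K\phi^2dm$. If $b_i\geq0$ are the eigenvalues of $B$, those of $BT$ are $b_i\sum_{j\neq i}b_j\leq q$. Hence $B(T\xi,T\xi)\leq q\,T(\xi,\xi)$, and so $T(\xi,\xi)\leq q\int K\phi^2dm$. In particular,
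\begin{equation}\label{key}
T(w,w)\leq q\int K(z\cdot\nu)^2dm\leq p\kappa q,\qquad s^4\,T(w',w')\leq C\kappa q .
\end{equation}
It is essential that the first inequality holds with constant one.

\emph{Step 2: a differential inequality.} Let
\[
\omega=(1-\sqrt\kappa)_+^2,\qquad\alpha=-\frac{d\omega}{d\kappa}=\frac{(1-\sqrt\kappa)_+}{\sqrt\kappa}.
\]
Note that $\omega+\alpha\kappa\leq1$ and $(\omega+\alpha\kappa)^2\leq\alpha\sqrt\kappa$. By \eqref{ker}, $s\partial_sq=T_{ij}\Delta\Xi_{ij}$, and $\Delta\Xi_{ij}=\partial_l\Gamma_{lij}+\partial_iw_j$. We integrate by parts, using \eqref{id1}, $D\omega=-\alpha(w+Y)$ and the antisymmetry of $\Gamma_{lij}$ in $l,i$:
\begin{align*}
\int\omega\,s\partial_sq\,dx=\int\Big[&\alpha T(w+Y,w)-\omega\,Y'\cdot w+\alpha\theta\,(w+Y)\cdot Y-\omega\,(w'+Y')\cdot Y\\
&-\alpha(w+Y)_lB_{ij}\Gamma_{lij}+\tfrac12\omega\,\Gamma'_{lij}\Gamma_{lij}\Big]dx .
\end{align*}
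The same antisymmetry gives
\[
|w_lB_{ij}\Gamma_{lij}|\leq|\Gamma|\int K|w\wedge\nu|\,dm\leq|\Gamma|\sqrt{\theta\,T(w,w)} .
\]
Now add $\int q\,s\partial_s\omega\,dx=-\int\alpha q\,s\partial_s\kappa\,dx$. By \eqref{key}, the contribution of the middle term of \eqref{id2} dominates $\alpha T(w,w)$. Since $|Y|\leq C|\Gamma|$ and $|Y'|\leq C|\Gamma'|$, we obtain
\begin{equation}\label{ode}
s\partial_s\int\omega q\,dx+\int\alpha\kappa q\,dx\leq\int_{\{\kappa<1\}}(R_1+R_2)\,dx,
\end{equation}
where
\begin{align*}
R_1&=\alpha q\int J|z|\gamma\,dm+\omega|w\cdot Y'|+\alpha\theta|w\cdot Y|+\omega|w'\cdot Y|,\\
R_2&=C\alpha|\Gamma|\sqrt{\theta\,T(w,w)}+C\alpha\theta|\Gamma|^2+C\omega|\Gamma||\Gamma'| .
\end{align*}

\emph{Step 3: the error terms.} We work on $\{\kappa<1\}$, and split $\gamma$ according to whether Lemma \ref{growth} applies:
\[
G_1=L*\big(\gamma^2\one_{\{s\gamma^*\leq1/4\}}m\big),\qquad G_2=s^{-1}L*\big(\gamma\one_{\{s\gamma^*>1/4\}}m\big).
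\]
Since $g$ is tangent to $M$, we have $|\xi\cdot g|\leq|P\xi|\gamma$ for every vector $\xi$. Thus Cauchy--Schwarz and \eqref{ker} give
\begin{gather*}
|\xi\cdot Y'|+s^{-2}|\xi\cdot Y|\leq C\sqrt{T(\xi,\xi)G_1}+Cs|\xi|G_2,\\
\int J|z|\gamma\,dm\leq s^2\sqrt{\kappa G_1}+s^4G_2 .
\end{gather*}
With \eqref{crude} and \eqref{key}, it follows that
\begin{align*}
R_1&\leq C(\omega+\alpha\kappa)\sqrt{\kappa qG_1}+CG_2\leq\tfrac14\alpha\kappa q+C\sqrt\kappa\,G_1+CG_2,\\
R_2&\leq\tfrac14\alpha\kappa q+CF^2,\qquad\text{where }F=s^{-1}|\Gamma|+s|\Gamma'| .
\end{align*}
Let $G_3=s^{-1}|J*\Div\cW|+s|K*\Div\cW|$. By \eqref{hyp}, $F\leq G_3+C\sqrt{\kappa G_1}+Cs^2G_2$. Multiply this by $F$, and use $s^2F\leq C$ from \eqref{crude} in the last term. This gives $F^2\leq C(G_3^2+\kappa G_1+G_2)$. Hence \eqref{ode} becomes
\begin{equation}\label{ode2}
s\partial_s\int\omega q\,dx+\frac12\int\alpha\kappa q\,dx\leq C\int\big(\beta(\kappa)G_1+G_2+G_3^2\big)\,dx .
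\end{equation}

We integrate \eqref{ode2} with respect to $ds/s$. Since $p-2-\frac p4>d$, \eqref{har} gives $L*\beta(\kappa)\leq C\beta(\kappa)$. So by \eqref{cross}, the first term on the right contributes at most $C\int\gamma^2dm$. The second contributes $C\int\gamma\gamma^*dm$. The third contributes at most $C\int|\cW|^2dx$ by Plancherel's theorem, as $\widehat K_1$ and $\widehat J_1$ are bounded and rapidly decreasing.

Because $M$ is smooth and \emph{embedded}, $|\nu(y)\wedge\nu(y')|=O(|y-y'|)$ on $\supp m$. Therefore $\int q\,dx=O(s)$ as $s\to0$, and there is no boundary term at $s=0$. We conclude that
\[
\int_0^\infty\!\!\int\alpha\kappa q\,dx\,\frac{ds}s\leq C\cE .
\]

For $x\in B_s(y)$ we have $K(x-y)K(x-y')\geq cs^{-d}K(y-y')$, and $\kappa(x)$ is comparable to $\kappa(y)$. So for a dimensional $c_0\in(0,1)$,
\[
\int_0^\infty\!\!\int_{\{\kappa_s\leq c_0\}}\sqrt{\kappa_s}\,I_s\,dm\,\frac{ds}s\leq C\cE .
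\]
Apply this to a small multiple of $m$, depending on $d$ and $N$. Since $\kappa_s$ and $I_s$ change by bounded factors when $s$ ranges over a dyadic interval, the proposition follows.
\end{proof}

We next select, at each point, roughly the first scale at which $\kappa_s$ reaches $1$. Define $S(y)$ by
\begin{equation}\label{S}
S(y)^{-1}=\max_{s\in2^{\mathbb Z}}\;s^{-1}\min(\kappa_s(y),1)^4 .
\end{equation}
Since $\kappa_s=O(s)$ as $s\to0$, this is locally a maximum over finitely many $s$. Thus $S$ is positive and locally Lipschitz.

\begin{cor}\label{scale}
The function $S$ has the following properties.
\begin{enumerate}[(a)]
\item $\kappa_r(y)\leq C(1+r/S(y))^p$ for all $r>0$.
\item $\int|\nabla\log S|^2dm\leq C\cE$.
\item For each $\delta>0$, the set of $y\in\supp m$ with
\[
S(y)\leq1,\qquad S(y)\gamma^*(y)\leq\tfrac18,\qquad m(B_{S(y)/4}(y))\leq\delta S(y)^{d-2}
\]
has $m$-measure at most $C\delta(|m|+\cE)$.
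\end{enumerate}
\end{cor}

\begin{proof}
We have $\kappa_s(y)<1$ for all dyadic $s<S(y)$, so (a) follows from \eqref{basic}.

Let $s$ attain the maximum in \eqref{S} at $y\in\supp m$; then $s\leq S(y)$. If $s\gamma^*(y)\leq\frac18$, Lemma \ref{growth} gives $\kappa_{2s}^4\geq4\kappa_s^4$ at $y$, whereas maximality gives $\min(\kappa_{2s},1)^4\leq2\kappa_s^4$. This forces $\kappa_s^4\geq\frac12$. Hence
\begin{equation}\label{good}
s\gamma^*(y)\leq\tfrac18\quad\Longrightarrow\quad\kappa_s(y)\geq\tfrac12\ \text{ and }\ s\leq S(y)\leq2s .
\end{equation}
Almost everywhere on the set where $s$ is a maximiser, $\nabla\log S=-4\nabla\log\min(\kappa_s,1)$. This vanishes a.e.\ where $\kappa_s\geq1$. Where $s\gamma^*>\frac18$, its length is at most $C\gamma^*$ by \eqref{basic}. In the remaining case $\frac12\leq\kappa_s\leq1$, and \eqref{id1} gives
\[
|\nabla\kappa_s|\leq|Pw|+|Y|\leq\sqrt{p\kappa_sI_s}+\gamma^*\kappa_s .
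\]
So (b) follows from Proposition \ref{tilt}.

For (c), let $E_s$ be the part of the set in question on which $s$ is a maximiser. If $E_s\neq\emptyset$ then $s\leq1$, and $\frac12\leq\kappa_s\leq C$ on $E_s$ by \eqref{good} and (a). Any ball of radius $s/8$ meeting $E_s$ has $m$-measure at most $C\delta s^{d-2}$. Using \eqref{har},
\begin{align*}
m(E_s)&\leq C\int_{E_s}\kappa_s\,\beta(\kappa_s)\,dm\\
&\leq C\int\beta(\kappa_s(y'))\int_{E_s}s^{2-d}\langle(y-y')/s\rangle^{-3p/4}dm(y)\,dm(y')\leq C\delta\int\beta(\kappa_s)\,dm .
\end{align*}
Summing over $s\leq1$ and using \eqref{cross} proves (c).
\end{proof}

\section{The uniform estimate}\label{s3}

Section \ref{s31} puts the argument of Choi \& Wang in operator form. In Section \ref{s32} we deduce Theorem \ref{A} from two propositions, which are proved in Sections \ref{s33} and \ref{s34}.

We write $\mu$ for the area measure of $\Sigma$, $\|\cdot\|$ for the norm of $L^2(\mu)$, and $\cB_r(x)$ for geodesic balls in $\Sp$. We shall use the monotonicity formula \cite[\S17]{Sim83}, which on the sphere gives
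\begin{equation}\label{mono}
r^{-n}\mu(\cB_r(x))\leq CR^{-n}\mu(\cB_R(x))\qquad(x\in\Sp,\ 0<r\leq R\leq\pi).
\end{equation}

\subsection{The estimate of Choi \& Wang in operator form}\label{s31}

The hypersurface $\Sigma$ is connected and separates $\Sp$ into two domains \cite{CW83}. Suppose that $\phi$ is continuous on $\Sp$ and smooth up to $\Sigma$ from each side, and let $[\phi]$ be the sum of its two outward normal derivatives. Add Reilly's formula \cite{Rei77} for the two domains. The mean curvature vanishes and the terms $A(\nabla\phi,\nabla\phi)$ cancel, leaving
\begin{equation}\label{reilly}
\int_{\Sp\setminus\Sigma}\big(|D^2\phi|^2+n|D\phi|^2-(\Delta\phi)^2\big)=2\int_\Sigma\nabla[\phi]\cdot\nabla\phi .
\end{equation}
We identify a function on $\Sigma$ with its harmonic extension to both sides, unless another extension is specified, and put $\cN\phi=[\phi]$. Then $\int_\Sigma\phi\,\cN\phi=\int_\Sp|D\phi|^2$, so $\cN$ is self-adjoint and non-negative, and its kernel consists of the constants. The two-sided identity \eqref{reilly} is used in \cite{Che26}, and the operator $\cN$ in \cite{Zha26}. Let
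\[
\cA(\phi,\xi)=\int_\Sigma\Big(\nabla\phi\cdot\nabla\xi-\frac n2\phi\xi\Big),\qquad\cA(\phi)=\cA(\phi,\phi).
\]
Then \eqref{reilly} reads
\begin{equation}\label{accr}
2\cA(\phi,\cN\phi)=\int_{\Sp\setminus\Sigma}|D^2\phi|^2\geq0\qquad\text{for all }\phi\in C^\infty(\Sigma).
\end{equation}
Taking $\phi$ to be a first eigenfunction gives \eqref{CW}. In other words, $\cA\geq0$ on functions of mean zero.

For $\sigma>0$ let $\cR=\sigma(\sigma+\cN)^{-1}$. Since $(1-\cR)\phi=\sigma^{-1}\cN\cR\phi$, \eqref{accr} gives
\begin{equation}\label{contr}
\cA(\cR\phi,(1-\cR)\phi)\geq0,\qquad\text{and hence}\qquad\cA(\cR\phi)+\cA((1-\cR)\phi)\leq\cA(\phi).
\end{equation}
The same holds for the $L^2$ inner product, and so also for the Dirichlet form of $\Sigma$. Thus neither $\cR$ nor $1-\cR$ increases $\|\phi\|$ or $\|\nabla\phi\|$. Both preserve the space of mean-zero functions, on which they do not increase $\cA$. Finally, with
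\[
Q(\phi,\xi)=\int_\Sp D\phi\cdot D\xi+\sigma\int_\Sigma\phi\xi,\qquad Q(\xi)=Q(\xi,\xi),
\]
we have
\begin{equation}\label{weak}
Q(\cR\phi,\xi)=\sigma\int_\Sigma\phi\xi\qquad\text{for all }\xi\in H^1(\Sp).
\end{equation}
In particular $Q(\cR\phi)\leq\sigma\|\phi\|^2$. If $\phi\geq0$ is Lipschitz and non-zero, then $\cR\phi$ is $C^1$ up to $\Sigma$ from each side, and $0<\cR\phi\leq\max\phi$ by the maximum principle.

\subsection{Proof of Theorem \ref{A}}\label{s32}

Let $\cC\subset\R^{n+2}\setminus\{0\}$ be the cone over $\Sigma$. It is an embedded minimal hypersurface, and we use the notation of Section \ref{s2} with $M=\cC$ and $d=n+2$. Functions on the sphere are extended to be homogeneous of degree zero.

\begin{prop}\label{p1}
Suppose that $\lambda_1(\Sigma)\leq\frac n2+\ep$, where $0<\ep\leq1$. Then there are $\sigma>0$, $u\in C^\infty(\Sigma)$ and a non-zero Lipschitz function $\Psi\geq0$ on $\cC$, supported in $\{\frac12\leq|x|\leq\frac32\}$, with the following properties. Here $m_0=\Psi\cH$, $\fm=|m_0|$ and $\Omega=\{\Psi>0\}\subset\cC$.
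\begin{enumerate}[(i)]
\item $\cH(\Omega)\leq C\fm$, and on $\Omega$ we have $|u|\leq4$ and $\Psi\leq Cu^2$.
\item There is a tangent field $e$ with $\int_\Omega|e|^2d\cH\leq C\ep\fm$ such that, for all compactly supported Lipschitz $\xi$ on $\cC$,
\[
\int_\cC\Big(\nabla u\cdot\nabla\xi-\frac n{2|x|^2}u\xi\Big)d\cH=\int_\cC e\cdot\nabla\xi\,d\cH .
\]
\item $m_0$ satisfies \eqref{hyp} with $\int\gamma^2dm_0\leq C\fm$ and $\int|\cW|^2dx\leq C\ep\fm/\sigma$.
\item There is $W\in L^2(\R^{n+2})$ with $\int|W|^2dx\leq C\ep\fm/\sigma$ such that, for all $Z\in C_c^\infty(\R^{n+2})$,
\[
\Big|\int Z\,\nabla u\,dm_0\Big|^2\leq C\Big(\int_{\supp Z}|W|^2dx\Big)\Big(\int|DZ|^2dx+\sigma\int Z^2dm_0\Big).
\]
\end{enumerate}
\end{prop}

\begin{prop}\label{p2}
The functions constructed in Proposition \ref{p1} have the following further property. For each $\delta\in(0,1)$ there is $\eta_*=\eta_*(n,\delta)>0$ such that, if $y\in\cC$, $\Psi(y)\geq\delta$, $t>0$ and
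\[
\sigma\,m_0(B_r(y))\leq\eta_*r^n\qquad\text{for all }0<r\leq t/\eta_*,
\]
then $t\leq\delta$, $\sigma\cH(B_t(y))\leq t^n$, and $|u-u(y)|\leq\delta$ on $\Omega\cap B_t(y)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{A}]
We choose small constants $\delta_0,\delta,\eta,\ep$ in this order, each depending only on $n$ and its predecessors, with $\ep\leq\eta\leq1$. Suppose that $\lambda_1(\Sigma)\leq\frac n2+\ep$. We apply Section \ref{s2} to
\[
m=\frac\sigma\eta\,m_0,\qquad|m|=\frac\sigma\eta\,\fm .
\]
By Proposition \ref{p1}(iii), $\cE\leq C(1+\ep/\eta)|m|\leq C|m|$.

\emph{Step 1: a set of good points.} By Proposition \ref{p1}(i) and Corollary \ref{scale}(c), we can fix $\delta_0=\delta_0(n)\in(0,1)$ so that both $\{\Psi<2\delta_0\}$ and the set in Corollary \ref{scale}(c) with parameter $2\delta_0$ have $m$-measure at most $|m|/4$. Let $\delta\leq\delta_0$ be so small that $m\{\gamma^*>1/(8\delta)\}\leq|m|/4$. By \eqref{basic} and Corollary \ref{scale}(a),
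\[
\sigma m_0(B_r(y))\leq C\eta\,(1+r/S(y))^pr^n .
\]
So if $\eta=\eta(n,\delta)$ is small, Proposition \ref{p2} applies with $t=6S(y)$ whenever $\Psi(y)\geq\delta_0$. At such points,
\begin{equation}\label{reg}
6S(y)\leq\delta,\qquad\sigma\cH(B_{6S(y)}(y))\leq CS(y)^n,\qquad|u-u(y)|\leq\delta\ \text{ on }\Omega\cap B_{6S(y)}(y).
\end{equation}
It follows that on a set $G$ with $m(G)\geq|m|/4$ we have both $\Psi(y)\geq2\delta_0$ and $m(B_{S(y)/4}(y))\geq2\delta_0S(y)^n$.

\emph{Step 2: cutoff functions.} Fix a smooth radially non-increasing $\rho$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. Put $\rho_s=s^{-n}\rho(\cdot/s)$ and $\vartheta_s=\rho_s*m\leq C\kappa_s$. For a Lipschitz function $\phi$ on $\cC$ and $y\in\cC$, we claim that
\begin{equation}\label{smooth}
\big|\nabla\big(\rho_s*(\phi m)\big)-\rho_s*\big((\nabla\phi+\phi g)m\big)\big|(y)\leq C\sqrt{\kappa_s(y)I_s(y)}\sup_{\Omega\cap B_s(y)}|\phi| .
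\end{equation}
Indeed, by \eqref{fv} the vector on the left is $\int(P(y)-P(y'))D\rho_s(y-y')\phi(y')\,dm(y')$. The operator norm of $P(y)-P(y')$ is $|\nu(y)\wedge\nu(y')|$, so \eqref{smooth} follows from Cauchy--Schwarz.

Fix Lipschitz functions $\chi',\chi''$ with values in $[0,1]$, such that $\chi'=0$ on $[0,\delta_0]$, $\chi'=1$ on $[2\delta_0,\infty)$, $\chi''=1$ on $[1,2]$ and $\supp\chi''\subset[\frac12,4]$. For dyadic $s$ define, on $\cC$,
\[
\chi_s=\chi'(\Psi)\,\chi'(\vartheta_s)\,\chi''(S/s),\qquad\Omega_s=\supp\chi_s .
\]
Only finitely many $\chi_s$ are non-zero, and each point lies in at most four of the sets $\Omega_s$. At each point of $G$, some $\chi_s$ equals $1$. On $\Omega_s$ we have $\Psi\geq\delta_0$, $\vartheta_s\geq\delta_0$ and $c\leq\kappa_s\leq C$. Also $|\nabla\vartheta_s|\leq C(\sqrt{I_s}+\gamma^*)$ there, by \eqref{smooth} with $\phi=1$. Hence Proposition \ref{p1}(i), Proposition \ref{tilt} and Corollary \ref{scale}(b) give
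\begin{equation}\label{cut}
\sum_s\int\chi_s^2u^2\,d\cH\geq c\,\fm,\qquad\sum_s\int_{\Omega_s}\big(1+|\nabla\chi_s|^2+I_s+(\gamma^*)^2\big)d\cH\leq C\fm .
\end{equation}
The constants here do not depend on $\delta$, $\eta$ or $\ep$.

\emph{Step 3: local averages of $u$ have small gradient.} Near $\Omega_s$ let
\[
u_s=\vartheta_s^{-1}\rho_s*(um),\qquad V_s=\rho_s*(\nabla u\,m).
\]
For $y\in\Omega_s$ we have $3s\leq6S(y)$, so $|u-u_s(y)|\leq2\delta$ on $\Omega\cap B_s(y)$ by \eqref{reg}. Applying \eqref{smooth} to $\phi=u-u_s(y)$ gives
\begin{equation}\label{us}
|u-u_s|\leq2\delta,\qquad|\nabla u_s|\leq C|V_s|+C\delta\big(\sqrt{I_s}+\gamma^*\big)\qquad\text{on }\Omega_s .
\end{equation}
By Proposition \ref{p1}(iv) with $Z=\rho_s(y-\cdot)$,
\[
|V_s(y)|^2\leq C\frac{\sigma^2}{\eta^2}s^{-n}\int_{B_s(y)}|W|^2dx\qquad(y\in\Omega_s).
\]
Moreover $m(\Omega_s\cap B_s(x))\leq Cs^n$ for every $x$.

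For fixed $x$, at most $C/\eta$ scales $s$ have $\Omega_s\cap B_s(x)\neq\emptyset$. To see this, let $y\in\Omega_s\cap B_s(x)$ and $y'\in\Omega_{s'}\cap B_{s'}(x)$ with $s'\leq s$. Then $B_s(y')\subset B_{3s}(y)$, so monotonicity on $\cC$ and \eqref{reg} give
\[
\delta_0(s')^n\leq m(B_{s'}(y'))\leq C\frac\sigma\eta\Big(\frac{s'}s\Big)^{n+1}\cH(B_s(y'))\leq\frac C\eta\,\frac{s'}s\,(s')^n .
\]
Thus $s/s'\leq C/\eta$. By Fubini's theorem, $\sum_s\int_{\Omega_s}|V_s|^2dm\leq C\ep\eta^{-2}|m|$. Together with \eqref{cut} and \eqref{us}, this yields
\begin{equation}\label{small}
\sum_s\int_{\Omega_s}|\nabla u_s|^2d\cH\leq C\big(\delta^2+\ep\eta^{-2}\big)\fm .
\end{equation}

\emph{Step 4: conclusion.} Let $X=\sum_s\int\chi_s^2|\nabla u|^2d\cH$. Take $\xi=\chi_s^2(u-u_s)$ in Proposition \ref{p1}(ii) and sum over $s$. Young's inequality and \eqref{cut}--\eqref{small} give
\[
X\leq C\sum_s\int_{\Omega_s}\big(|\nabla u_s|^2+\delta^2|\nabla\chi_s|^2+\delta+|e|^2\big)d\cH\leq C\big(\delta+\ep\eta^{-2}\big)\fm .
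\]
Taking instead $\xi=\chi_s^2u$ and using \eqref{cut}, we get
\[
c\,\fm\leq\sum_s\int\frac n{2|x|^2}\chi_s^2u^2\,d\cH\leq C\big(X+\sqrt{X\fm}+\sqrt\ep\,\fm\big).
\]
These two inequalities are incompatible if $\delta=\delta(n)$ is small, $\eta=\eta(n,\delta)$ is as in Step 1, and $\ep=\delta\eta^2$. The theorem follows with $c_n=\ep$.
\end{proof}

\subsection{Proof of Proposition \ref{p1}}\label{s33}

We first localise an eigenfunction in the spectrum of $\cN$.

\begin{lem}\label{window}
Suppose that $\lambda_1(\Sigma)\leq\frac n2+\ep$, where $0<\ep\leq1$. There are $\sigma>0$ and smooth mean-zero functions $u\neq0$, $v$, $f_2$ on $\Sigma$ such that $u=\cR^2f_2$, $\cN v=\sigma u$, and
\begin{gather}
\|f_2\|^2+\|\nabla f_2\|^2\leq C\|u\|^2,\qquad\cA(u)+\cA(v)\leq C\ep\|u\|^2,\label{w1}\\
\int_{\Sp\setminus\Sigma}\big(|D^2v|^2+v^2\big)\leq C\ep\sigma\|u\|^2.\label{w2}
\end{gather}
\end{lem}

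\begin{proof}
Let $f$ be a first eigenfunction with $\|f\|=1$, so that $\cA(f)\leq\ep$. For each $\sigma$ put
\[
f_1=\cR(1-\cR)f=\sigma\partial_\sigma(\cR f),\qquad f_2=(1-\cR)f_1,\qquad u=\cR^2f_2,\qquad v=\cR^3f_1 .
\]
Then $\cN v=\sigma u$. By \eqref{contr} with $\phi=\cR f$,
\[
\sigma\partial_\sigma\cA(\cR f)=2\cA(f_1,\cR f)=2\cA(f_1)+2\cA(f_1,\cR^2f)\geq2\cA(f_1).
\]
Since $0\leq\cA(\cR f)\leq\ep$, we get $\int_0^\infty\cA(f_1)\frac{d\sigma}\sigma\leq\frac\ep2$. (This is an instance of the quadratic estimate for accretive operators, cf.\ \cite{McI86}.) By the spectral theorem, $\int_0^\infty\|f_1\|^2\frac{d\sigma}\sigma=\frac16$ and $\int_0^\infty\|u\|^2\frac{d\sigma}\sigma=\frac1{504}$. So for some $\sigma$,
\[
\|f_1\|^2+\ep^{-1}\cA(f_1)\leq336\|u\|^2 .
\]
The contraction properties of $\cR$ and $1-\cR$ now give \eqref{w1}. By \eqref{accr} and Cauchy--Schwarz for $\cA$,
\[
\int_{\Sp\setminus\Sigma}|D^2v|^2=2\sigma\cA(v,u)\leq C\ep\sigma\|u\|^2 .
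\]

To bound $\int_\Sp v^2$, let $z\in H^1(\Sp)$ solve $Q(z,\xi)=\int_\Sp v\xi$ for all $\xi$. Then $z$ is smooth up to $\Sigma$ from each side, $-\Delta z=v$ off $\Sigma$, and $[z]=-\sigma z$. By \eqref{reilly},
\[
\int_{\Sp\setminus\Sigma}|D^2z|^2+2\sigma\|\nabla z\|^2\leq\int_\Sp v^2 .
\]
We also have $\int_\Sp Dv\cdot Dz=\sigma\int_\Sigma uz$, and therefore $\int_\Sp v^2=\sigma\int_\Sigma(u+v)z$. Polarising \eqref{reilly} gives
\[
\int_{\Sp\setminus\Sigma}\langle D^2v,D^2z\rangle=\sigma\int_\Sigma\nabla(u-v)\cdot\nabla z-n\sigma\int_\Sigma uz=\sigma\cA(u-v,z)-\frac n2\int_\Sp v^2 .
\]
If $\phi$ has mean zero, then subtracting the mean from $\xi$ shows that
\begin{equation}\label{dual}
|\cA(\phi,\xi)|\leq\cA(\phi)^{1/2}\|\nabla\xi\|\qquad\text{for all }\xi .
\end{equation}
Hence $\int_\Sp v^2\leq C\sqrt{\ep\sigma}\,\|u\|\,(\int_\Sp v^2)^{1/2}$, which completes the proof of \eqref{w2}.
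\end{proof}

We record three consequences. First, by \eqref{dual} there is a tangent field $e_0$ on $\Sigma$ with $\|e_0\|^2\leq C\ep\|u\|^2$ and $\cA(u,\xi)=\int_\Sigma e_0\cdot\nabla\xi$ for all $\xi$.

Second, following \cite{Che26}, consider the homogeneous extension $\sigma^{-1}|x|v$ of degree one. Its gradient jumps by $-u\nu$ across $\cC$. Its distributional Hessian on $\R^{n+2}\setminus\{0\}$ is therefore $W_0-u\,\nu\otimes\nu\,\cH$, where $W_0$ is the classical Hessian off $\cC$. The tensor $W_0$ is homogeneous of degree $-1$, and $|W_0|\leq C\sigma^{-1}(|D^2v|+|v|)$ on $\Sp$. Since Hessians are curl-free,
\begin{equation}\label{curl}
\curl(u\,\nu\otimes\nu\,\cH)=\curl W_0,\qquad\int_\Sp|W_0|^2\leq C\ep\sigma^{-1}\|u\|^2 .
\end{equation}
Contracting the last two indices and using minimality,
\begin{equation}\label{div}
\nabla u\,\cH=D\tr W_0-\Div W_0 .
\end{equation}
For a Lipschitz function $\phi$ on $\cC$,
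\begin{equation}\label{pair}
\langle\curl(\phi\,\nu\otimes\nu\,\cH),Z\rangle=-\int_\cC\phi\,\nu_j(\nu_i\nabla_l-\nu_l\nabla_i)Z_{lij}\,d\cH
\end{equation}
involves only tangential derivatives of $Z$. By mollification, \eqref{curl} and \eqref{div} may therefore be tested against Lipschitz fields with compact support in $\R^{n+2}\setminus\{0\}$.

Third, let $h=\cR|f_2|+\cR^2|f_2|>0$. Since $\cN u=\sigma(\cR f_2-u)$, on $\Sp$ we have
\begin{equation}\label{h}
|u|\leq h,\qquad|\Delta u|\leq\sigma h\mu,\qquad\Delta h\leq\sigma h\mu,
\end{equation}
the last two in the sense of measures. By \eqref{w1} and Section \ref{s31},
\begin{equation}\label{hen}
\|h\|^2+\|\nabla u\|^2+\|\nabla h\|^2+\sigma^{-1}\int_\Sp\big(|Du|^2+|Dh|^2\big)\leq C\|u\|^2 .
\end{equation}

We next localise in amplitude. The measure
\[
\mathfrak e=\big(h^2+|\nabla u|^2+|\nabla h|^2+\ep^{-1}|e_0|^2\big)\mu+\big(\sigma^{-1}|Du|^2+\sigma^{-1}|Dh|^2+\ep^{-1}\sigma|W_0|^2\big)\,d\mathrm{vol}
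\]
on $\Sp$ has mass at most $C\|u\|^2$. So for some $j\in\mathbb Z$, the integral of $u^2$ over $\Sigma\cap\{2^j\leq h\leq2^{j+1}\}$ is positive and at least $c\,\mathfrak e\{2^{j-1}<h<2^{j+2}\}$. After multiplying $f_2,u,v,h,e_0,W_0$ by $2^{-j}$, we may assume that
\begin{equation}\label{level}
\mathfrak e(U)\leq C\fm',\qquad\text{where }U=\{\tfrac12<h<4\}\subset\Sp,\quad\fm'=\int_{\Sigma\cap\{1\leq h\leq2\}}u^2>0 .
\end{equation}
In particular $\mu(U)\leq C\fm'$. Fix $\chi\in C_c^\infty((\frac12,4))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[1,2]$. Let $\zeta(x)=(1-2\big||x|-1\big|)_+$. We define
\begin{equation}\label{def}
a=\chi(h)u,\qquad b=\cR(a^2|_\Sigma),\qquad\psi=a^2b^2,\qquad\Psi=\zeta^2\psi,\qquad\Phi=\zeta^2\chi(h)^2b^2u .
\end{equation}
These formulas define $a,b,\psi$ on $\Sp$, and $\Psi,\Phi$ on $\R^{n+2}$. Note that $|a|\leq4$, $0<b\leq16$ and $\Psi=\Phi u$. The factor $b$ allows us to replace $\mu$ by $\psi\mu$ in the following lemma.

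\begin{lem}\label{mult}
For all $Z\in C_c^\infty(\R^{n+2})$,
\[
\int\big(|D(\Phi Z)|^2+|D(\Psi Z)|^2\big)dx\leq C\Big(\int|DZ|^2dx+\sigma\int Z^2dm_0\Big).
\]
\end{lem}

\begin{proof}
Let $\xi$ be Lipschitz on $\Sp$. If $k=\cR\phi>0$ with $\phi\geq0$, testing \eqref{weak} with $\xi^2/k$ gives $\int_\Sp\xi^2|D\log k|^2\leq4Q(\xi)$. This applies to $k=h$ and to $k=2h+u\in[h,3h]$. Hence $\int_U\xi^2(|Du|^2+|Dh|^2)\leq CQ(\xi)$, and so
\[
\int_\Sp|D(\chi(h)^2u^i\xi)|^2\leq CQ(\xi)\qquad(i=1,2).
\]
Next, testing \eqref{weak} for $b$ with $b^3\xi^2$ gives
\[
\int_\Sp\big(3b^2\xi^2|Db|^2+2b^3\xi\,Db\cdot D\xi\big)+\sigma\int_\Sigma b^4\xi^2=\sigma\int_\Sigma a^2b^3\xi^2\leq16\sigma\int_\Sigma\psi\xi^2 .
\]
Thus $Q(b^2\xi)\leq C\int_\Sp|D\xi|^2+C\sigma\int_\Sigma\psi\xi^2$. Combine these two bounds, apply the result to $\xi=(\zeta^2Z)(r\,\cdot)$, and integrate over $r\in[\frac12,\frac32]$. This controls the angular derivatives. The radial derivatives contribute at most $C\int_{B_2}(|DZ|^2+Z^2)$, which is at most $C\int|DZ|^2$ by Hardy's inequality.
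\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
We first show that $\fm\geq c\fm'$. By \eqref{level},
\[
Q(a^2)\leq C\sigma\fm',\qquad\|\nabla b\|^2\leq\|\nabla(a^2)\|^2\leq C\fm',\qquad\int_\Sigma a^4\geq\frac{(\fm')^2}{\mu(U)}\geq c\fm' .
\]
By \eqref{weak}, $\sigma\int_\Sigma a^4=Q(b,a^2)\leq Q(b)^{1/2}Q(a^2)^{1/2}$ and $Q(b)=\sigma\int_\Sigma a^2b$. Hence $\int_\Sigma a^2b\geq c\fm'$. By Cauchy--Schwarz, $\int_\Sigma\psi\geq c\fm'$, as required.

Properties (i) and (ii) now follow from \eqref{level} and \eqref{def}, with $e(x)=|x|^{-1}e_0(x/|x|)$. Let $W$ equal $W_0$ where $\frac12<|x|<\frac32$ and $x/|x|\in U$, and zero elsewhere. Then $\int|W|^2\leq C\ep\fm/\sigma$. Testing \eqref{div} with $\Psi Z$ and using Lemma \ref{mult} gives (iv).

For (iii), \eqref{pair} and \eqref{curl} give
\[
\langle\curl(\nu\otimes\nu\,m_0),Z\rangle=\langle\curl W_0,\Phi Z\rangle+\int_\cC u\,\nu_j(\nu_i\nabla_l\Phi-\nu_l\nabla_i\Phi)Z_{lij}\,d\cH .
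\]
By Lemma \ref{mult}, the first term on the right is a linear functional of norm at most $C(\ep\fm/\sigma)^{1/2}$ with respect to $(\int|DZ|^2dx+\sigma\int|Z|^2dm_0)^{1/2}$. By the Riesz representation theorem, it equals $\langle\Div\cW+\mathbf c_1m_0,Z\rangle$ with
\[
\int|\cW|^2dx+\sigma^{-1}\int|\mathbf c_1|^2dm_0\leq C\ep\fm/\sigma .
\]
Finally, \eqref{def} gives
\[
|u\nabla\Phi|+|\nabla\Psi|\leq C\sqrt\Psi\,\big(1+|\nabla u|+|\nabla h|+|\nabla b|\big).
\]
So the second term equals $\langle\mathbf c_2m_0,Z\rangle$, where $\int(|\mathbf c_2|^2+|g|^2)dm_0\leq C\fm$. We take $\mathbf c=\mathbf c_1+\mathbf c_2$ and $\gamma=|\mathbf c|+|g|$.
\end{proof}

\subsection{Proof of Proposition \ref{p2}}\label{s34}

We show that smallness of the weighted area $\psi\mu$ forces smallness of $\mu$ at smaller scales, and that this makes $u$ almost constant. The first lemma is an inequality of Fefferman--Phong type, cf.\ \cite{Fef83}. Its last assertion also follows from Zhao's lower bound for the first non-zero eigenvalue of $\cN$ \cite{Zha26}.

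\begin{lem}\label{FP}
There is $N=N(n)\geq1$ such that, for $y\in\Sigma$, $r\leq1$ and Lipschitz $\xi$,
\begin{equation}\label{fp1}
r^{-n-1}\int_{\cB_r(y)}\xi^2\leq Cr^{1-n}\int_{\cB_r(y)}|D\xi|^2+\frac C{\mu(\cB_{r/N}(y))}\int_{\cB_r(y)}\xi^2d\mu .
\end{equation}
Moreover $\int_\Sp\xi^2\leq CQ(\xi)$ and $\sigma\mu(\Sigma)\geq c$.
\end{lem}

\begin{proof}
Let $\cB$ be a ball of radius $r\leq1$, or the whole sphere with $r=1$, and let $\bar\xi$ be the mean of $\xi$ over $\cB$. Suppose that a measure $\mu'$ satisfies $\mu'(\cB_\varrho(x))\leq\Theta\varrho^n$ for all $x$ and $\varrho$. Then
\begin{equation}\label{trace}
\int_\cB|\xi-\bar\xi|^2d\mu'\leq C\Theta r\int_\cB|D\xi|^2 .
\end{equation}
Indeed, the standard bound $|\xi(x)-\bar\xi|\leq C\int_\cB\dist(x,\cdot)^{-n}|D\xi|$ and Cauchy--Schwarz give $|\xi(x)-\bar\xi|^2\leq Cr^{1/2}\int_\cB\dist(x,\cdot)^{1/2-n}|D\xi|^2$, and we integrate this against $\mu'$.

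By \eqref{mono}, we may take $\cB=\Sp$, $\mu'=\mu$ and $\Theta=C\mu(\Sigma)$. With $\xi=u$, which has mean zero on $\Sigma$, \eqref{hen} then gives $\sigma\mu(\Sigma)\geq c$. For general $\xi$ we get $\bar\xi^2\leq C\int_\Sp|D\xi|^2+2\mu(\Sigma)^{-1}\|\xi\|^2\leq CQ(\xi)$. The Poincar\'e inequality now gives $\int_\Sp\xi^2\leq CQ(\xi)$.

For \eqref{fp1}, let $E=\Sigma\cap\cB_{r/N}(y)$ and $\tau=(r/N)^2$. Let $\phi_t=e^{t\Delta^\Sigma}\one_E$ and $\mu'=\phi_\tau\mu\leq\mu$. Since $\Delta^\Sigma|x-y|^2\leq2n$, we have $\int|x-y|^2d\mu'\leq(1+2n)\tau\mu(E)$. So $\mu'(\cB_r(y))\geq\frac12\mu(E)$ if $N$ is large.

The mean curvature vector of $\Sigma$ in $\R^{n+2}$ has length $n$. By Huisken's computation \cite{Hui90}, the function $\Gamma_t=(t_0-t)^{-n/2}e^{-|x-x_0|^2/4(t_0-t)}$ therefore satisfies $(\partial_t+\Delta^\Sigma)\Gamma_t\leq\frac{n^2}4\Gamma_t$. Hence $\int\phi_\tau\Gamma_\tau\,d\mu\leq C\int_E\Gamma_0\,d\mu$. Taking $t_0=\tau+\varrho^2$ gives $\mu'(\cB_\varrho(x_0))\leq Cr^{-n}\mu(E)\varrho^n$. Now \eqref{trace} bounds $\bar\xi^2$ by the right side of \eqref{fp1}, and the Poincar\'e inequality completes the proof.
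\end{proof}

\begin{lem}\label{wall}
For each $\delta\in(0,1)$ the following holds whenever $0<\eta\leq\eta(n,\delta)$. Suppose that $y\in\Sigma$, $b(y)\geq\delta/4$, $t>0$, and
\[
\sigma\int_{\cB_r(y)}\psi\,d\mu\leq\eta\,r^{n-1}\qquad\text{for all }0<r\leq t/\eta .
\]
Then $t\leq1$ and $\sigma\mu(\cB_t(y))\leq\delta t^{n-1}$.
\end{lem}

\begin{proof}
All balls are centred at $y$. Let $r_0>0$ be the infimum of those $r$ for which $r=1$ or $\sigma\mu(\cB_r)>\delta r^{n-1}$. If the conclusion fails, then $r_0\leq t$. Put $R=\min(r_0/\eta,1)$. For $r\leq r_0$, \eqref{mono} gives $\sigma r^{1-n}\mu(\cB_r)\leq Cr/r_0$. Since $\psi\leq C$, it follows that
\[
\int_0^R\sigma r^{1-n}\int_{\cB_r}\psi\,d\mu\,\frac{dr}r\leq\int_0^{r_0/\eta}\min\Big(\eta,\frac{Cr}{r_0}\Big)\frac{dr}r\leq C\sqrt\eta .
\]
By \eqref{weak}, $\Delta b=\sigma(b-a^2)\mu$. Therefore
\begin{equation}\label{b4}
\Delta(b^4)\geq\cD-64\,\sigma\psi\mu,\qquad\text{where }\cD=|D(b^2)|^2d\mathrm{vol}+\sigma b^4\mu .
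\end{equation}
The mean of $b^4$ over $\partial\cB_r$ is bounded by $C$, and its derivative in $r$ is $\Delta(b^4)(\cB_r)/|\partial\cB_r|$. So for small $\eta$ this mean is at least $c\delta^4$ for all $r\leq R$, and
\begin{equation}\label{Dsum}
\int_0^Rr^{1-n}\cD(\cB_r)\frac{dr}r\leq C .
\end{equation}

Suppose first that $r_0\leq\sqrt\eta$. Then $R/r_0\geq\eta^{-1/2}$ and $\sigma\mu(\cB_{2r_0})\geq\delta r_0^{n-1}$. For $2Nr_0\leq r\leq R$, \eqref{mono} gives $\sigma\mu(\cB_{r/N})\geq c\delta r^{n-1}$. Hence \eqref{fp1} with $\xi=b^2$ gives $r^{1-n}\cD(\cB_r)\geq c\delta^5$ for these $r$. This contradicts \eqref{Dsum} when $\eta$ is small.

Suppose instead that $r_0>\sqrt\eta$. For small $\eta$ we then have $R=1$ and $t/\eta>\pi$, so $\sigma\int_\Sigma\psi\leq C\eta$. Integrating \eqref{b4} over the sphere gives $Q(b^2)\leq C\eta$. By Lemma \ref{FP}, $c\delta^4\leq\int_\Sp b^4\leq C\eta$, which is again impossible for small $\eta$.
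\end{proof}

\begin{lem}\label{cont}
There is $\delta_1=\delta_1(n)>0$ with the following property. If $y\in\Sigma$, $t\leq1$ and $\sigma\mu(\cB_t(y))\leq\delta_1t^{n-1}$, then for $0<\tau\leq\frac1{100}$ and $y'\in\cB_{\tau t}(y)$,
\[
|u(y)-u(y')|\leq C\sqrt\tau\,\big(h(y)+h(y')\big).
\]
\end{lem}

\begin{proof}
Let $\cB\subset\cB_{t/2}(y)$ be a ball of radius $r$, and let $G_\cB$ be its Dirichlet Green function. The 3G theorem of Cranston, Fabes \& Zhao \cite{CFZ88} for uniformly elliptic operators in divergence form, applied after rescaling, states that
\[
\frac{G_\cB(x,z)G_\cB(z,x')}{G_\cB(x,x')}\leq C\big(\dist(x,z)^{1-n}+\dist(z,x')^{1-n}\big).
\]
By \eqref{mono}, $\sigma\int_\cB\dist(x,\cdot)^{1-n}d\mu\leq C\delta_1r/t$ for $x\in\cB$. Every non-negative superharmonic function $k$ on $\cB$ is an increasing limit of Green potentials. Consequently
\begin{equation}\label{3G}
\sigma\int_\cB G_\cB(x,z)k(z)\,d\mu(z)\leq C\delta_1\frac rt\,k(x)\qquad(x\in\cB).
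\end{equation}
By \eqref{h}, the bounded continuous function $k=h+\sigma G_{\cB_{t/2}(y)}(h\mu)$ is superharmonic on $\cB_{t/2}(y)$. If $\delta_1$ is small, \eqref{3G} gives $h\leq k\leq2h$. So the mean of $h$ over $\partial\cB_{t/8}(y)$ is at most $2h(y)$. Applying \eqref{3G} on $\cB_{2r}(x)$, we also find
\begin{equation}\label{hmu}
\sigma r^{1-n}\int_{\cB_r(x)}h\,d\mu\leq C\frac rt\,h(x)\qquad\text{for }x\in\{y,y'\},\ r\leq t/8 .
\end{equation}

On $\cB=\cB_{t/8}(y)$, write $u$ as the sum of its Poisson integral and the Green potential of $-\Delta u$, and recall \eqref{h}. The values of the Poisson integral at $y$ and $y'$ differ by at most $C\tau h(y)$. In the Green potential, the region $\cB_{2\tau t}(y)$ contributes at most $C\tau(h(y)+h(y'))$, as we see by summing \eqref{hmu} over dyadic radii. At distance about $r\geq2\tau t$ from $y$ we have $|G_\cB(y,\cdot)-G_\cB(y',\cdot)|\leq C\tau t\,r^{-n}$. So by \eqref{hmu}, each of the remaining dyadic annuli contributes at most $C\tau h(y)$ to the difference. There are at most $C\log(1/\tau)$ of them, and the lemma follows.
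\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
We may assume that $\delta\leq\delta_1$. Let $\hat y=y/|y|$. From $\Psi(y)\geq\delta$ we get $b(\hat y)\geq\delta/4$ and $\zeta(y)\geq c\sqrt\delta$. For $r\leq\pi$, consider the points $\lambda x$ with $x\in\Sigma\cap\cB_r(\hat y)$ and $|\lambda-|y||\leq c\sqrt\delta\,r$. If $c$ is small, they lie in $B_{2r}(y)$ and satisfy $\zeta\geq c\sqrt\delta$. The hypothesis therefore gives
\[
\sigma\int_{\cB_r(\hat y)}\psi\,d\mu\leq C\delta^{-3/2}\eta_*\,r^{n-1}\qquad\text{for }0<r\leq t/(2\eta_*),
\]
where the case $r>\pi$ follows from the case $r=\pi$.

Put $t_1=t/\sqrt{\eta_*}$. For small $\eta_*$, Lemma \ref{wall} applies at $\hat y$ with radius $t_1$ and $\eta=2\sqrt{\eta_*}$. It gives $t_1\leq1$ and $\sigma\mu(\cB_{t_1}(\hat y))\leq\delta t_1^{n-1}$. In particular $t\leq\sqrt{\eta_*}$. The ball $B_t(y)$ projects radially into $\cB_{4t}(\hat y)$, so \eqref{mono} gives
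\[
\sigma\cH(B_t(y))\leq Ct\,\sigma\mu(\cB_{4t}(\hat y))\leq C\sqrt{\eta_*}\,t^n .
\]
Since $h\leq4$ on $\Omega$, Lemma \ref{cont} with radius $t_1$ and $\tau=4\sqrt{\eta_*}$ gives $|u-u(y)|\leq C\eta_*^{1/4}$ on $\Omega\cap B_t(y)$. All three conclusions follow when $\eta_*=\eta_*(n,\delta)$ is small enough.
\end{proof}

With Propositions \ref{p1} and \ref{p2} proved, Theorem \ref{A} follows from the argument in Section \ref{s32}.

\begin{thebibliography}{99}
\bibitem{BB04} A.~Barros and G.~P.~Bessa, \emph{Estimates of the first eigenvalue of minimal hypersurfaces of $\mathbb S^{n+1}$}, arXiv:math/0410493.
\bibitem{Bre13} S.~Brendle, \emph{Minimal surfaces in $S^3$: a survey of recent results}, Bull. Math. Sci. 3 (2013), 133--171.
\bibitem{Che26} R.~Chen, \emph{Yau's first eigenvalue conjecture for embedded minimal hypersurfaces with constant scalar curvature}, arXiv:2611.26893.
\bibitem{CS09} J.~Choe and M.~Soret, \emph{First eigenvalue of symmetric minimal surfaces in $\mathbb S^3$}, Indiana Univ. Math. J. 58 (2009), 269--281.
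\bibitem{CS85} H.~I.~Choi and R.~Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985), 387--394.
\bibitem{CW83} H.~I.~Choi and A.~N.~Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. 18 (1983), 559--562.
\bibitem{CFZ88} M.~Cranston, E.~Fabes and Z.~Zhao, \emph{Conditional gauge and potential theory for the Schr\"odinger operator}, Trans. Amer. Math. Soc. 307 (1988), 171--194.
\bibitem{DSS24} J.~A.~J.~Duncan, Y.~Sire and J.~Spruck, \emph{An improved eigenvalue estimate for embedded minimal hypersurfaces in the sphere}, Int. Math. Res. Not. 2024, no.~18, 12556--12567.
\bibitem{EI84} A.~El Soufi and S.~Ilias, \emph{Le volume conforme et ses applications d'apr\`es Li et Yau}, S\'em. Th\'eorie Spectrale et G\'eom\'etrie, Institut Fourier, 1983--1984.
\bibitem{Fef83} C.~Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. 9 (1983), 129--206.
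\bibitem{Hui90} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.
\bibitem{JTZ26} A.~Jim\'enez, C.~Tapia Chinchay and D.~Zhou, \emph{A lower bound for the first eigenvalue of a minimal hypersurface in the sphere}, Rev. Mat. Iberoam. 42 (2026), 261--278.
\bibitem{Kis78} C.~O.~Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978), 137--148.
\bibitem{Mat95} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem{McI86} A.~McIntosh, \emph{Operators which have an $H_\infty$ functional calculus}, Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986), 210--231.
\bibitem{Rei77} R.~C.~Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977), 459--472.
\bibitem{Sim83} L.~Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.
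\bibitem{TY13} Z.~Tang and W.~Yan, \emph{Isoparametric foliation and Yau conjecture on the first eigenvalue}, J. Differential Geom. 94 (2013), 521--540.
\bibitem{YY80} P.~C.~Yang and S.-T.~Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 7 (1980), 55--63.
\bibitem{Yau82} S.-T.~Yau, \emph{Problem section}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton University Press, 1982, 669--706.
\bibitem{Yu26} J.~Yu, \emph{On the first eigenvalue of embedded minimal hypersurfaces in the unit sphere}, arXiv:2606.10962.
\bibitem{Zen25} L.~Zeng, \emph{The first eigenvalue of embedded minimal hypersurfaces in the unit sphere I: Yau's conjecture}, preprint, 2025.
\bibitem{Zha23} Y.~Zhao, \emph{First eigenvalue of embedded minimal surfaces in $S^3$}, arXiv:2304.06524.
\bibitem{Zha26} Y.~Zhao, \emph{The first eigenvalue of embedded minimal hypersurfaces in the unit sphere}, arXiv:2603.20890.
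\end{thebibliography}
\end{document}
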